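\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qn}[thm]{Question}

\newcommand{\A}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\td}{\operatorname{tr.deg}}

\title{A characterization of the varieties with finite-dimensional automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

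\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a variety over an algebraically closed field of any characteristic, not assumed to be affine, complete or normal. We prove that $\Aut^\circ(X)$ is a semi-abelian variety if and only if $X$ has no non-trivial $\Ga$-action, and that it is an algebraic group if and only if the connected unipotent groups acting on $X$ with finite kernel have bounded dimension. Both results come from theorems on arbitrary affine ind-groups. We deduce Arzhantsev's conjecture on $2$-transitive automorphism groups over ground fields of infinite transcendence degree, in particular over $\mathbb C$.

\smallskip
\noindent
{\bf Keywords}. Automorphism Group, Ind-group, Rigid Variety, Derivation with a Slice.

\noindent
{\bf 2020 MSC}. Primary: 14J50; Secondary: 14R20, 14L30, 13N15.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of arbitrary characteristic. A variety is an integral separated $k$-scheme of finite type. For a variety $X$, we write $\Aut^\circ(X)$ for the group of automorphisms which can be joined to the identity by an irreducible algebraic family, and $\SAut(X)$ for the subgroup generated by all $\Ga$-actions. We call $X$ {\it rigid} if $\SAut(X)$ is trivial.

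A basic problem about $\Aut^\circ(X)$ is to decide when it is an algebraic group. It always is when $X$ is complete (\cite{MO}). C.P. Ramanujam showed that it is one whenever it has finite dimension (\cite{R}), so the problem is to recognize finite dimension. For affine varieties in characteristic zero, A. Perepechko and M. Zaidenberg conjectured that $\Aut^\circ(X)$ is a torus when $X$ is rigid \cite[Conjecture 1.0.1]{PZ}. After results on the maximal torus (\cite{AG}) and on surfaces (\cite{PZ}, \cite{BP}), Perepechko recently proved this conjecture, together with its analogue for semirigid affine varieties (\cite{P}).

Much less is known for varieties which are neither affine nor complete. S. Iitaka obtained semi-abelian automorphism groups when the logarithmic Kodaira dimension is non-negative (\cite{I}), a condition stronger than rigidity. In general, even the existence of one non-trivial connected algebraic subgroup has had to be assumed. V.L. Popov proved under this assumption that a variety with a generically $2$-transitive automorphism group is unirational \cite[Theorem 5]{Po}. Under the same assumption, I. Arzhantsev proved for quasi-affine $X$ of dimension at least two that $2$-transitivity of $\Aut(X)$ on an open orbit implies infinite transitivity of $\SAut(X)$ there. He conjectured that the assumption is superfluous \cite[Conjecture 1]{A}.

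Our construction is related to the use of derivations with a slice by N. Dasgupta and N. Gupta. They show that an affine domain $B$ of characteristic zero is rigid exactly when every locally nilpotent derivation of $B[t]$ with a slice annihilates $B$ \cite[Lemma 3.1]{DG}; this rests on a leading term argument of Crachiola and Makar-Limanov (\cite{CML}). Now a family $g(t)$ of automorphisms of $B$ gives a derivation
$$
D=g\circ\frac{\partial}{\partial t}\circ g^{-1}, \qquad \text{with } Dt=1 \text{ and } \exp(sD)|_B=g(t)g(t+s)^{-1}.
$$
So their lemma implies that a rigid ring has no non-constant family of automorphisms over $\A^1$. Over another curve, $D$ need not be locally nilpotent, but it still has a slice. Moreover, the formula for its exponential makes sense in every characteristic and in every ind-group. We shall obtain algebraic subgroups as limits of this exponential at the points at infinity of the curve.

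The main theorems read as follows.

\medskip
\noindent
{\bf Theorem \ref{rigid}.} {\it For a variety $X$, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (I)] $\Aut^\circ(X)$ is a semi-abelian variety.
\item[\rm (II)] $X$ is rigid.
\end{enumerate}}

\noindent
{\bf Theorem \ref{alg}.} {\it For a variety $X$, conditions {\rm (I)} and {\rm (II)} below are equivalent. In characteristic zero they are also equivalent to {\rm (III)}.
\begin{enumerate}
\item[\rm (I)] $\Aut^\circ(X)$ is an algebraic group.
\item[\rm (II)] The connected unipotent groups acting on $X$ with finite kernel have bounded dimension.
\item[\rm (III)] For some $n$, the group $\Ga^n$ has no faithful action on $X$.
\end{enumerate}}

\noindent
{\bf Theorem \ref{trans}.} {\it Suppose that $k$ has infinite transcendence degree over its prime field, and that $\Aut(X)$ is $2$-transitive on an open orbit $X_0\subseteq X$. Then $\SAut(X)$ is transitive on $X_0$, and $X$ is unirational. If in addition $k$ has characteristic zero and $X$ is quasi-affine of dimension at least two, then $\SAut(X)$ is infinitely transitive on $X_0$.}

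\medskip

Theorem \ref{trans} proves Arzhantsev's conjecture over these fields. The case of finite transcendence degree remains open (Question \ref{qbar}). For affine $X$ in characteristic zero, Theorems \ref{rigid} and \ref{alg} follow from \cite{P}, and we claim no priority for that case or its consequences. What we add is non-affine varieties, positive characteristic and abstract ind-groups. In particular, we show that every affine ind-group of positive dimension contains $\Ga$ or $\Gm$, and that every one of infinite dimension contains algebraic subgroups of arbitrarily large dimension.

Section 2 collects definitions and quoted results. Sections 3 and 4 treat ind-groups, and Section 5 transfers the results to varieties. Section 6 deals with transitivity, and Section 7 contains examples.

\section{Preliminaries}

{\bf Notation:}

Tensor products are taken over $k$. We fix an algebraic closure $\Omega$ of $k(t)$ and a valuation ring $O$ of $\Omega$ lying over $k[t]_{(t)}$. Its residue field is $k$, and $\rho$ denotes reduction of $O$-points to $k$-points. We write $\Gamma$ for the group of $k$-automorphisms $\sigma$ of $\Omega$ with $\sigma(O)=O$. Thus $\rho\circ\sigma=\rho$ for $\sigma\in\Gamma$.

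\medskip
\noindent
{\bf Definitions:}

An {\it affine ind-group} is a group $\cG$ which is the union of a directed system of affine algebraic sets $V_\alpha$, the inclusions being closed immersions, such that $(x,y)\mapsto xy^{-1}$ is a morphism from each $V_\alpha\times V_\alpha$ to some $V_\beta$. This is the usual notion (\cite{FK}), except that we allow uncountable systems. We put $\dim\cG=\sup\dim V_\alpha$.

An {\it algebraic subset} of $\cG$ is a closed subset of some $V_\alpha$. An {\it algebraic subgroup} is an algebraic subset which is a subgroup; it is a linear algebraic group. A subgroup is {\it closed} if it meets each $V_\alpha$ in a closed set; it is then an affine ind-group. A {\it morphism} to $\cG$ is a morphism to some $V_\alpha$. For a $k$-algebra $R$, the set $\cG(R)=\bigcup V_\alpha(R)$ is a group. If $R\subseteq R'$ and $V$ is an algebraic subset, then $V(R')\cap\cG(R)=V(R)$.

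The union of the irreducible algebraic subsets through the identity $e$ is denoted by $\cG^\circ$. We call $\cG$ {\it connected} if $\cG=\cG^\circ$. In that case, for each $a\in\cG$ there is a morphism from a smooth irreducible affine curve to $\cG$ whose image contains $e$ and $a$.

A {\it family of automorphisms} of a variety $X$, parametrized by a variety $Y$, is a $Y$-automorphism $g$ of $Y\times X$. It has {\it finite fibres} if the map $y\mapsto g_y$ has finite fibres.

\begin{lem}\label{comp}
For an affine ind-group $\cG$, the set $\cG^\circ$ is a closed subgroup with $\dim\cG^\circ=\dim\cG$. It is an algebraic subgroup if this dimension is finite.
\end{lem}

\begin{proof}
If $Y,Y'$ are irreducible algebraic subsets through $e$, so are $Y^{-1}$ and $\overline{YY'}$. Hence $\cG^\circ$ is a subgroup. Each irreducible component of $V_\alpha$ lies in one coset of $\cG^\circ$, which gives closedness and the equality of dimensions. If $Y$ has maximal dimension, then $Y=\overline{YY'}\supseteq Y'$ for all $Y'$, so $Y=\cG^\circ$.
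\end{proof}

When we say that $\Aut^\circ(X)$ is an algebraic group, we mean the structure in the next theorem (\cite{R}; see also \cite{CKRS}).

\begin{thm}\label{ram}
Suppose that the families of automorphisms of $X$ with finite fibres have parameter spaces of bounded dimension. Then $\Aut^\circ(X)$ is a connected algebraic group acting algebraically on $X$, and every family with members in $\Aut^\circ(X)$ is given by a morphism to this group.
\end{thm}

Reduction preserves dimension \cite[Chapter II, \S 8]{Mu}.

\begin{lem}\label{red}
Let $M$ be an irreducible closed subset of $\A^n_\Omega$. Then $\rho(M(\Omega)\cap O^n)$ is closed in $\A^n_k$, and is either empty or of dimension $\dim M$.
\end{lem}

We shall form one quotient, using \cite[Corollary 6.3]{Ar} and \cite[Th\'eor\`eme 16.6]{LMB}.

\begin{thm}\label{quot}
Let a linear algebraic group $B$ act on a variety $Y$ so that $Y\times B\to Y\times Y$ is a closed immersion. Then $Y$ is a $B$-torsor over a separated algebraic space $Y/B$ of finite type, and there is a finite surjective morphism from a variety to $Y/B$.
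\end{thm}

From \'etale cohomology we need three facts \cite[Chapter VI]{Mi}.

\begin{thm}\label{et}
Let $Z$ be a variety of dimension $d$, and $\ell$ a prime invertible in $k$.
\begin{enumerate}
\item[\rm (i)] If $Z$ is affine, then $H^i(Z,\bZ/\ell)=0$ for $i>d$.
\item[\rm (ii)] If $Z$ is complete, then $H^{2d}(Z,\bZ/\ell)\neq0$.
\item[\rm (iii)] A Zariski locally trivial $\A^m$-bundle over $Z$ has the same $\bZ/\ell$-cohomology as $Z$.
\end{enumerate}
\end{thm}

In place of resolution of singularities we use \cite[Theorem 4.1]{dJ}.

\begin{thm}\label{dj}
For every variety $X$ there are a smooth projective variety $\overline W$, an open subset $W\subseteq\overline W$, and a proper, surjective, generically finite morphism $W\to X$.
\end{thm}

\section{A characterization of tori}

In this section we determine the connected affine ind-groups which do not contain $\Ga$ (Theorem \ref{tori}). Let $\cG$ be an affine ind-group and $\Lambda=k[u,u^{-1}]$. To $g\in\cG(k((t)))$ we attach
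$$
h(t,u)=g(ut)\,g(t)^{-1}\in\cG\big(\Lambda((t))\big).
$$
In the notation of Section 1, $h^{-1}$ is $\exp(sD)|_B$ with $s=(u-1)t$. The group law of the exponential takes the form
\begin{equation}\label{coc}
h(t,uv)=h(ut,v)\,h(t,u),\qquad h(t,1)=e.
\end{equation}
We call $h$ the {\it cocycle} of $g$. Choose algebraic subsets $V\subseteq V'$ such that $e\in V$, $h$ is a point of $V$, and $VV\subseteq V'$. Embed $V'$ as a closed subset of $\A^n$ with $e$ at the origin, and write
$$
h=\sum_{i\geq -N}h_i(u)t^i,\qquad h_i\in\Lambda^n,\quad h_i(1)=0.
$$
The first lemma resembles \cite[Lemma 3.1(ii)]{DG}.

\begin{lem}\label{slice}
Suppose that $\cG$ does not contain $\Ga$. Then $h\in\cG(\Lambda[[t]])$, and $u\mapsto h(0,u)$ is a homomorphism $\Gm\to\cG$.
\end{lem}

\begin{proof}
Expand $h_i(1+s)=\sum_{j\geq1}a_{ij}s^j$, and suppose that $h_i\neq0$ for some $i<0$. Since $i\geq-N$, the maximum
$$
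\mu=\max\{-i/j~|~a_{ij}\neq0\}
$$
exists and is a positive rational number. We have $i+\mu j\geq0$ whenever $a_{ij}\neq0$, and
$$
\alpha(x)=\sum_{i+\mu j=0}a_{ij}x^j
$$
is a non-constant polynomial map.

Let $b$ be a denominator of $\mu$. In (\ref{coc}), substitute the units $u=1+t^\mu x$ and $v=1+t^\mu y$ of $k[x,y][[t^{1/b}]]$. The three terms become
$$
\sum a_{ij}t^{i+\mu j}(x+y+t^\mu xy)^j,\qquad
\sum a_{ij}t^{i+\mu j}(1+t^\mu x)^iy^j,\qquad
\sum a_{ij}t^{i+\mu j}x^j .
$$
These are points of $V$ with coordinates in $k[x,y][[t^{1/b}]]$. Reducing modulo $t^{1/b}$, we find that $\alpha$ takes values in $V$ and that $\alpha(x+y)=\alpha(y)\alpha(x)$ in $\cG$. The image of $\alpha$ is then a connected unipotent group of dimension one. It is isomorphic to $\Ga$, a contradiction.

The last assertion is (\ref{coc}) at $t=0$.
\end{proof}

\begin{lem}\label{nopole}
If $h\in\cG(\Lambda[[t]])$ and $h(0,u)=e$, then $g\in\cG(k[[t]])$.
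\end{lem}

\begin{proof}
The product $V\times V\to V'$ has the form $x+y+m(x,y)$, where $m$ vanishes on $V\times\{e\}$ and on $\{e\}\times V$. So $m$ can be written with monomials each of which involves both $x$ and $y$. Since $h_i=0$ for $i\leq0$, the coefficient of $t^i$ in (\ref{coc}), for $i\geq1$, is
$$
h_i(uv)=u^ih_i(v)+h_i(u)+m_i,
$$
where $m_i$ is a polynomial in the coordinates of $u^jh_j(v)$ and $h_j(u)$ with $0<j<i$.

Assume inductively that $h_j\in k[u]^n$ for $j<i$. Then no monomial $(uv)^{-r}$ with $r>0$ occurs on the right, so $h_i\in k[u]^n$. It follows that $g(ut)=h(t,u)g(t)$ has coordinates in $k[u]((t))$. A term $t^{-r}$ in a coordinate of $g$ would give a term $u^{-r}t^{-r}$ in $g(ut)$. Hence $g$ has no pole.
\end{proof}

\begin{lem}\label{central}
If $\cG$ is connected and does not contain $\Ga$, then every algebraic homomorphism $\lambda:\Gm\to\cG$ has central image.
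\end{lem}

\begin{proof}
Let $\gamma:C\to\cG$ be a morphism from a smooth irreducible affine curve, and put $\delta(c,c')=\gamma(c)\gamma(c')^{-1}$. It suffices to show that the values of $\delta$ commute with $\lambda(\Gm)$. Let $W$ be the closure of the set of their conjugates under $\lambda(\Gm)$. Conjugation defines a $\bZ$-grading of $k[W]$. We must show that $f\circ\delta=0$ for each homogeneous $f\in k[W]$ of degree $w\neq0$.

A local parameter $t$ at a point of $C$ gives an embedding $k[C]\subseteq k[[t]]$. For $r\in\bZ$, the cocycle of $\lambda(t^r)\gamma(t)$ is
$$
\lambda(u^r)\cdot\lambda(t^r)\,\delta(ut,t)\,\lambda(t^r)^{-1}.
$$
By Lemma \ref{slice}, $\lambda(t^r)\delta(ut,t)\lambda(t^r)^{-1}$ lies in $W(\Lambda[[t]])$. Thus $t^{rw}f(\delta(ut,t))\in\Lambda[[t]]$ for every $r\in\bZ$, which forces $f(\delta(ut,t))=0$. The maps
$$
k[C]\otimes k[C]\to k[[t_1,t_2]]\to k[u][[t]],\qquad t_1\mapsto ut,\quad t_2\mapsto t,
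$$
are injective. Hence $f\circ\delta=0$.
\end{proof}

\begin{thm}\label{tori}
For a connected affine ind-group $\cG$, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (I)] $\cG$ is commutative and is the union of its algebraic tori.
\item[\rm (II)] $\cG$ does not contain $\Ga$.
\end{enumerate}
In particular, every affine ind-group of positive dimension contains $\Ga$ or $\Gm$.
\end{thm}

\begin{proof}
${\rm (I)}\Rightarrow{\rm (II)}$ An element of a subgroup $U\cong\Ga$ lies in a torus $T$. It is both unipotent and semisimple in the algebraic group $UT$, and so is trivial. This is absurd.

${\rm (II)}\Rightarrow{\rm (I)}$ Let $\gamma:C\to\cG$ be a morphism from a smooth irreducible affine curve with $e\in\gamma(C)$, and let $\overline C$ be the smooth completion. Expansion at $p\in\overline C\setminus C$ gives $g_p\in\cG(k((t)))$. Let $h$ be its cocycle and $\lambda_p(u)=h(0,u)$ the homomorphism of Lemma \ref{slice}. By Lemma \ref{central}, $\lambda_p$ is central, so the cocycle of $\lambda_p(t)^{-1}g_p(t)$ is $\lambda_p(u)^{-1}h(t,u)$. Lemma \ref{nopole} gives
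$$
\lambda_p(t)^{-1}g_p(t)\in\cG(k[[t]]).
$$
The finitely many groups $\lambda_p(\Gm)$ generate a central torus $T$, which acts by multiplication on the affine variety $W=\overline{T\gamma(C)}$. For $f\in k[W]^T$ we have $f(g_p)=f(\lambda_p(t)^{-1}g_p)\in k[[t]]$. So $f\circ\gamma$ is regular on $\overline C$, and therefore constant. The $T$-orbits in $W$ are cosets, hence closed, and invariants of a torus separate closed orbits. Thus $\gamma(C)\subseteq T$. Every element of $\cG$ therefore lies in a central torus.

The last assertion follows on applying this to the identity component.
\end{proof}

\section{A characterization of algebraic groups}

In this section we characterize algebraic groups among connected affine ind-groups (Theorem \ref{indalg}). We again take limits of the cocycle, now in the form $\sigma(g)g^{-1}$ with $\sigma\in\Gamma$, and modulo a given algebraic subgroup. Limit groups of unbounded curves go back to Y. Peterzil and C. Steinhorn (\cite{PS}). Lemma \ref{grow} adapts to cosets in an ind-group their description as stabilizers by M. Kamensky, S. Starchenko and J. Ye (\cite{KSY}).

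\begin{lem}\label{val}
\begin{enumerate}
\item[\rm (i)] For an irreducible affine curve $C$, the set $C(\Omega)\setminus C(O)$ is a finite union of $\Gamma$-orbits.
\item[\rm (ii)] A variety $Z$ with $Z(\Omega)=Z(O)$ is complete.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that any two extensions of a valuation ring to an algebraic closure are conjugate.

(i) A point $c\in C(\Omega)\setminus C(O)$ is an embedding $k(C)\to\Omega$ such that $c^{-1}(O)$ is one of the finitely many places of $C$ at infinity. Suppose that $c$ and $c'$ give the same place. Choose a $k$-automorphism $\sigma$ of $\Omega$ with $\sigma c=c'$. The rings $\sigma(O)$ and $O$ have the same intersection with $c'(k(C))$. After composing $\sigma$ with an automorphism over that field, we have $\sigma\in\Gamma$.

(ii) Suppose that $Z$ is not complete, and let $\overline Z$ be a completion. There is a morphism from a smooth irreducible curve $C$ to $\overline Z$ which sends the generic point into $Z$ and some point $p$ outside $Z$. Embed $k(C)$ in $\Omega$ by sending a local parameter at $p$ to $t$. After a conjugation over $k(t)$, the ring $O$ lies over $\cO_{C,p}$. The resulting $\Omega$-point of $Z$ is not in $Z(O)$.
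\end{proof}

\begin{lem}\label{grow}
Let $H$ be a connected algebraic subgroup of an affine ind-group $\cG$. If $\cG(\Omega)\neq\cG(O)H(\Omega)$, then $\cG$ has an algebraic subgroup of dimension $\dim H+1$.
\end{lem}

\begin{proof}
Put $E=\cG(O)H(\Omega)$, and let $N$ be the kernel of the homomorphism $\rho:\cG(O)\to\cG$. Define an equivalence relation on $\cG(\Omega)$ by
$$
x\sim n\,\sigma(x)\,b\qquad(n\in N,\ \sigma\in\Gamma,\ b\in H(\Omega)).
$$
The group $\cG=\cG(k)$ normalizes $N$ and is fixed by $\Gamma$. So it acts by left multiplication on the set of classes $[x]$. The set $E$ is a union of classes and is stable under $\cG$.

Take $g\in\cG(\Omega)\setminus E$. As $\td_k\Omega=1$, the point $g$ is a generic point of an irreducible closed curve $C\subseteq\cG$. The irreducible set $M=\overline{CH}$ is a union of cosets of $H$. It is not a single coset, since $g\notin E$. Hence $\dim M=\dim H+1$. The set $M\setminus CH$ is a union of cosets whose closure has dimension at most $\dim H$, so it consists of finitely many cosets $a_jH$. Therefore
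$$
M(\Omega)=C(\Omega)H(\Omega)\cup\bigcup_j a_jH(\Omega).
$$
By Lemma \ref{val}(i), the points of $M(\Omega)\setminus E$ lie in finitely many classes.

The translate $M_\Omega g^{-1}$ is closed in some $(V_\alpha)_\Omega$ and contains $e$. By Lemma \ref{red},
$$
Z=\rho\big(M(\Omega)g^{-1}\cap\cG(O)\big)
$$
is an algebraic subset of dimension $\dim H+1$. Since $M(\Omega)$ is stable under $\Gamma$ and under right multiplication by $H(\Omega)$, an element $a\in\cG$ belongs to $Z$ if and only if $a[g]=[x]$ for some $x\in M(\Omega)$. Such an $x$ is outside $E$, so there are only finitely many possibilities for $[x]$.

Thus $Z$ contains the stabilizer $P$ of $[g]$ and is a finite union of left cosets of $P$. The closure of $P$ is an algebraic subgroup of dimension $\dim Z$.
\end{proof}

\begin{lem}\label{bound}
Let $B$ be a connected solvable algebraic subgroup of $\cG$ such that $\cG(\Omega)=\cG(O)B(\Omega)$. Then $\dim\cG\leq2\dim B$.
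\end{lem}

\begin{proof}
Let $Y$ be an irreducible algebraic subset. Replacing it by $\overline{YB}$, we may assume that $YB=Y$. Then $Y(\Omega)=Y(O)B(\Omega)$. The action map $Y\times B\to Y\times Y$ is an isomorphism onto the inverse image of $B$ under $(y,y')\mapsto y^{-1}y'$. So Theorem \ref{quot} gives the quotient $Y/B$ and a finite surjection $Z\to Y/B$ from a variety $Z$.

Every $\Omega$-point of $Y/B$ lifts to $Y$, and hence extends to an $O$-point. The same holds for $Z$, because $Z\to Y/B$ is finite and $O$ is integrally closed. By Lemma \ref{val}(ii), $Z$ is complete.

The scheme $Y_1=Y\times_{Y/B}Z$ is finite over $Y$, hence affine. It is a $B$-torsor over $Z$, Zariski locally trivial since $B$ is connected and solvable. Let $T$ be a maximal torus of $B$. Then $Y_1/T$ is an affine variety, and it is a locally trivial bundle over $Z$ with fibre $B/T\cong\A^m$, where $m\leq\dim B$. Put $d=\dim Z$. By Theorem \ref{et}, $H^{2d}(Y_1/T,\bZ/\ell)\neq0$, and so $2d\leq d+m$. Hence $\dim Y=d+\dim B\leq2\dim B$.
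\end{proof}

\begin{thm}\label{indalg}
For an affine ind-group $\cG$, conditions {\rm (I)} and {\rm (II)} below are equivalent. In characteristic zero they are also equivalent to {\rm (III)}.
\begin{enumerate}
\item[\rm (I)] $\cG^\circ$ is an algebraic group.
\item[\rm (II)] The tori and the connected unipotent algebraic subgroups of $\cG$ have bounded dimension.
\item[\rm (III)] For some $n$, the group $\cG$ contains neither $\Ga^n$ nor $\Gm^n$.
\end{enumerate}
\end{thm}

\begin{proof}
The implications ${\rm (I)}\Rightarrow{\rm (II)}\Rightarrow{\rm (III)}$ are immediate.

${\rm (II)}\Rightarrow{\rm (I)}$ The dimension of a linear algebraic group is at most twice that of a Borel subgroup. So $\cG$ has a connected algebraic subgroup $H$ of maximal dimension. By Lemma \ref{grow}, $\cG(\Omega)=\cG(O)H(\Omega)$. Let $B$ be a Borel subgroup of $H$. Since $H/B$ is complete and $H\to H/B$ is locally trivial, $H(\Omega)=H(O)B(\Omega)$. Now apply Lemmas \ref{bound} and \ref{comp}.

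${\rm (III)}\Rightarrow{\rm (II)}$ Let $U$ be a unipotent group in characteristic zero. A maximal abelian ideal of its Lie algebra is its own centralizer. If this ideal has dimension $a$, then $U\supseteq\Ga^a$ and $\dim U\leq a+a^2$.
\end{proof}

\section{A characterization of the varieties with finite-dimensional automorphism group}

In this section we prove Theorems \ref{rigid} and \ref{alg}. In general $\Aut(X)$ is not an affine ind-group. We shall compare it with a group of automorphisms of a ring of sections. That ring need not be finitely generated, so we begin with such rings.

\begin{prop}\label{dom}
Let $S$ be a $k$-domain whose fraction field is finitely generated over $k$. Then $\Aut_k(S)$ is an affine ind-group in such a way that, for every affine algebraic set $Y$, the morphisms $Y\to\Aut_k(S)$ correspond to the $k[Y]$-algebra automorphisms of $k[Y]\otimes S$. The stabilizer of any $k$-subspace of $S$ is closed.
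\end{prop}

\begin{proof}
Let $R=k[Y]$, and let $\phi$ be an $R$-algebra automorphism of $R\otimes S$. By the coefficients of $x\in R\otimes S$ we mean the elements $(1\otimes l)(x)$, where $l$ is a linear form on $S$. Let $R_\phi\subseteq R$ be generated by the coefficients of all $\phi^{\pm1}(s)$ with $s\in S$. We claim that $R_\phi$ is finitely generated.

Choose finitely generated subalgebras $A\subseteq A'\subseteq S$ such that $A$ has the same fraction field as $S$ and $\phi^{\pm1}(A)\subseteq R\otimes A'$. The coefficients of $\phi^{\pm1}(A')$ generate a finitely generated algebra $R'\subseteq R_\phi$.

For $0\neq f\in A$, write $\phi(f)=\sum r_i\otimes a_i$ with $r_i\in R'$ and linearly independent $a_i\in A'$. Then $1\otimes f=\sum r_i\phi^{-1}(a_i)$. Applying a linear form which takes the value $1$ at $f$, we see that the $r_i$ generate the unit ideal of $R'$. Hence $\phi(f)$ is non-zero in the domain $(R'/\mathfrak p)\otimes S$ for every prime $\mathfrak p$ of $R'$. A finitely generated $R'$-module has a finite filtration with quotients of the form $R'/\mathfrak p$. So multiplication by $\phi(f)$ is injective on $M\otimes S$ for every $R'$-module $M$.

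Given $s\in S$, choose $f$ with $fs\in A$. Then $\phi(f)\phi(s)\in R'\otimes S$. Taking $M=R/R'$ gives $\phi(s)\in R'\otimes S$. The same applies to $\phi^{-1}$. Thus $R_\phi=R'$, as claimed.

The closed points of $\Spec R_\phi$ give distinct automorphisms of $S$. They form a subset $V_\phi\subseteq\Aut_k(S)$ whose coordinate ring is generated by the functions $g\mapsto l(g^{\pm1}s)$. Every inclusion $V_\phi\subseteq V_\psi$ is therefore a closed immersion. Disjoint unions of parameter spaces show that the $V_\phi$ form a directed system, and products show that $(x,y)\mapsto xy^{-1}$ is a morphism. The description of morphisms holds by construction. Finally, the stabilizer of a subspace $L$ is defined by the equations $l(g^{\pm1}s)=0$, where $s\in L$ and $l|_L=0$.
\end{proof}

\begin{cor}\label{domcor}
Let $S$ be as above, and $\cH$ a closed subgroup of $\Aut_k(S)$.
\begin{enumerate}
\item[\rm (i)] If $\cH$ does not contain $\Ga$, then $\cH^\circ$ is a torus.
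\item[\rm (ii)] If the connected unipotent algebraic subgroups of $\cH$ have bounded dimension, then $\cH^\circ$ is an algebraic group.
\end{enumerate}
\end{cor}

\begin{proof}
A torus of dimension $n$ in $\cH$ gives a $\bZ^n$-grading of $S$ in which $n$ linearly independent degrees occur. Non-zero elements of these degrees are algebraically independent, so $n\leq\td_kS$. Now (ii) follows from Theorem \ref{indalg}. In case (i), Theorem \ref{tori} shows that a torus of maximal dimension contains all the others and equals $\cH^\circ$.
\end{proof}

The next lemma will allow us to pass to the normalization.

\begin{lem}\label{norm}
Let $\nu:X'\to X$ be the normalization of a variety, and $g$ a family of automorphisms of $X'$ parametrized by $Y$. Suppose that $g_y$ descends to an automorphism of $X$ for all $y$ in a dense subset $Y_0\subseteq Y$. Then $g$ descends to a family of automorphisms of $X$.
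\end{lem}

\begin{proof}
If $\nu(x_1)=\nu(x_2)$, the equalities $\nu(g_y^{\pm1}x_1)=\nu(g_y^{\pm1}x_2)$ hold on $Y_0$, and hence on $Y$. Since $1\times\nu$ is closed and surjective, $g$ induces a homeomorphism of $Y\times X$. It remains to show that $g^{\pm1}$ preserve the subsheaf $\cO_{Y\times X}$ of $(1\times\nu)_*\cO_{Y\times X'}$.

The quotient sheaf $\mathcal Q$ is pulled back from $X$, so it is flat over $Y$. Let $f$ be a local section of $\cO_{Y\times X}$. On the open set where $g^*f$ is defined, its class generates a subsheaf $\mathcal L\subseteq\mathcal Q$. The restriction of the map $\mathcal L\to\mathcal Q$ to the fibre over $y$ is zero for $y\in Y_0$. By generic flatness of $\mathcal Q/\mathcal L$, it is injective for general $y$. So the support of $\mathcal L$ misses a dense set of fibres and does not dominate $Y$. As $\mathcal Q$ is flat over $Y$, we get $\mathcal L=0$. The argument for $g^{-1}$ is the same.
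\end{proof}

The ring in the following proof is a variant of the Cox construction (cf.\ \cite[Chapter 1]{ADHL}).

\begin{prop}\label{reduce}
For every variety $X$ there are a domain $S$ as in Proposition \ref{dom}, a closed subgroup $\cH\subseteq\Aut_k(S)$ acting on $X$ on the right, and an integer $c$, with the following properties.
\begin{enumerate}
\item[\rm (i)] Every morphism from an affine variety to $\cH$ defines a family of automorphisms of $X$.
\item[\rm (ii)] No algebraic subgroup $\Ga\subseteq\cH$ acts trivially on $X$.
\item[\rm (iii)] If $Y$ parametrizes a family of automorphisms of $X$ with finite fibres, then $\dim Y\leq\dim\cH+c$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $X$ is normal, with function field $K$. Choose $W\subseteq\overline W$ and $W\to X$ as in Theorem \ref{dj}, and put $d=[k(W):K]$. Cover $X$ by non-empty affine open sets $U_1,\dots,U_r$. Let $E_i$ be the sum of the prime divisors contained in $X\setminus U_i$, and $D_i=dE_i$. For $m\in\bZ^r$ write $D(m)=\sum m_iD_i$, and set
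$$
\cS=\bigoplus_{m\in\bZ^r}\cO_X(D(m))\,z^m,\qquad S=H^0(X,\cS)\subseteq K[z_1^{\pm1},\dots,z_r^{\pm1}].
$$
Then $z_i\in S$, and poles along $E_i$ can be cleared by powers of $z_i$. Hence
$$
H^0(U_i,\cS)=S_{z_i},\qquad H^0(U_i\cap U_j,\cS)=S_{z_iz_j}.
$$
In particular, $S_{z_i}$ has degree zero part $k[U_i]$, and $S$ has fraction field $K(z_1,\dots,z_r)$.

Let $q:\widehat X\to X$ be the relative spectrum of $\cS$. Since the $U_i\cap U_j$ are affine, the two formulas identify $\widehat X$ with $\Spec S\setminus V(I)$, where $I=\sqrt{(z_1,\dots,z_r)}$. Let $\cH$ be the group of automorphisms of $S$ which preserve $I$ and each homogeneous component. It is closed by Proposition \ref{dom}.

\smallskip
(i) Let $Y=\Spec R\to\cH$ be a morphism, and $\phi$ the corresponding automorphism of $R\otimes S$. It preserves the grading and $R\otimes I$. Acting on homogeneous fractions of degree zero, it defines a birational self-map $g$ of $Y\times X$ over $Y$.

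Fix $i$. As $\phi^{-1}(z_i)\in R\otimes I$, some power of $z_i$ lies in $(\phi(z_1),\dots,\phi(z_r))$. So in $R\otimes S_{z_i}$ we can write $1=\sum_jf_j$, where $f_j$ is a multiple of $\phi(z_j)$ and has degree zero. The open sets $f_j\neq0$ cover $Y\times U_i$. Since $\phi(z_j)$ is a unit in $(R\otimes S_{z_i})_{f_j}$, the map $\phi$ sends $k[U_j]$ into the degree zero part $(R\otimes k[U_i])_{f_j}$ of this ring. Hence $g$ is a morphism, and by symmetry an automorphism.

On $Y\times\widehat X$ we have $g\circ(1\times q)=(1\times q)\circ\Spec\phi$, because this holds at the generic point. So $g_y$ depends only on $\phi_y$. This defines the action of $\cH$ and proves (i).

\smallskip
(ii) Suppose that a subgroup $\Ga=\{\phi_x~|~x\in k\}$ fixes $K$. Then $\phi_x(z_i)=w_i(x)z_i$ with $w_i\in K[x]$ and $w_i(x)w_i(-x)=1$. Thus $w_i=w_i(0)=1$, and every $\phi_x$ is the identity, a contradiction.

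\smallskip
(iii) Put $c=r\dim\Pic^0(\overline W)$. There is a smooth open set $X_1\subseteq X$, with complement of codimension at least two, over which $W\to X$ is finite. Its inverse image $W_1$ is smooth, so $W_1\to X_1$ is flat of degree $d$.

Let $g$ be a family with finite fibres. We may assume that $Y$ is smooth. Pull back the line bundle $\cO(E_i)$ on the smooth locus $X_{\rm reg}$ along
$$
Y\times W_1\longrightarrow Y\times X_1\longrightarrow X_{\rm reg},
$$
where the second map is $(y,x)\mapsto g_y(x)$. Extend the result to a line bundle $L_i$ on the smooth variety $Y\times\overline W$. The $L_i$ define a morphism $Y\to\Pic(\overline W)^r$ whose image has dimension at most $c$. It is constant on a smooth affine locally closed subvariety $Y'=\Spec R$ with $\dim Y'\geq\dim Y-c$. After shrinking $Y'$, the restriction of each $L_i$ to $Y'\times\overline W$ is pulled back from $\overline W$.

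Restrict $g$ to $Y'$, fix $y_0\in Y'$, and take norms along $Y'\times W_1\to Y'\times X_1$. We find that $g^*(Y'\times D_i)$ is linearly equivalent to $Y'\times g_{y_0}^*D_i$ on $Y'\times X_1$, and hence on $Y'\times X$. Replacing $g_y$ by $g_yg_{y_0}^{-1}$, we obtain rational functions $w_i$ on $Y'\times X$ with
$$
g^*(Y'\times D_i)=Y'\times D_i+\dv w_i .
$$
Define $\phi(fz^m)=g^*(f)\,w^mz^m$ for $f\in k(Y'\times X)$. Then
$$
\dv(g^*(f)w^m)+Y'\times D(m)=g^*\big(\dv f+Y'\times D(m)\big).
$$
So $\phi$ defines an automorphism of $Y'\times\widehat X$ covering $g$ and, on global sections, a graded $R$-automorphism of $R\otimes S$. Each $\phi_y$ preserves $\widehat X$, and therefore $I$. We get a morphism $Y'\to\cH$. It has finite fibres because $\phi_y$ induces $g_y$. Hence $\dim Y'\leq\dim\cH$.

\smallskip
Now let $X$ be arbitrary. Construct $S$, $\cH'$ and $c$ for the normalization $X'$, and let $\cH$ consist of the elements of $\cH'$ which descend to automorphisms of $X$. For an algebraic subset $V\subseteq\cH'$, apply Lemma \ref{norm} to each irreducible component of the closure of $V\cap\cH$. This shows that $\cH$ is closed. The same lemma gives (i), and (ii) is inherited from $\cH'$. A family on $X$ with smooth parameter space lifts to $X'$, and the morphism $Y'\to\cH'$ constructed from the lift takes values in $\cH$. This gives (iii).
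\end{proof}

The two characterizations now follow.

\begin{thm}\label{rigid}
For a variety $X$, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (I)] $\Aut^\circ(X)$ is a semi-abelian variety.
\item[\rm (II)] $X$ is rigid.
\end{enumerate}
\end{thm}

\begin{proof}
${\rm (I)}\Rightarrow{\rm (II)}$ Every morphism from $\A^1$ to a semi-abelian variety is constant.

${\rm (II)}\Rightarrow{\rm (I)}$ By parts (i) and (ii) of Proposition \ref{reduce}, the group $\cH$ does not contain $\Ga$. By Corollary \ref{domcor}(i), $\dim\cH$ is finite. Proposition \ref{reduce}(iii) and Theorem \ref{ram} show that $\Aut^\circ(X)$ is an algebraic group. By Chevalley's structure theorem, it is an extension of an abelian variety by a connected linear group. The latter does not contain $\Ga$, so it is a torus.
\end{proof}

\begin{thm}\label{alg}
For a variety $X$, conditions {\rm (I)} and {\rm (II)} below are equivalent. In characteristic zero they are also equivalent to {\rm (III)}.
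\begin{enumerate}
\item[\rm (I)] $\Aut^\circ(X)$ is an algebraic group.
\item[\rm (II)] The connected unipotent groups acting on $X$ with finite kernel have bounded dimension.
\item[\rm (III)] For some $n$, the group $\Ga^n$ has no faithful action on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
The implications ${\rm (I)}\Rightarrow{\rm (II)}\Rightarrow{\rm (III)}$ are immediate. In characteristic zero, unipotent groups are torsion-free, and ${\rm (III)}\Rightarrow{\rm (II)}$ follows as in Theorem \ref{indalg}.

Assume (II), and take $\cH$ from Proposition \ref{reduce}. Every unipotent group of positive dimension contains $\Ga$. So by part (ii) of that proposition, each connected unipotent algebraic subgroup of $\cH$ acts on $X$ with finite kernel. By Corollary \ref{domcor}(ii), $\dim\cH$ is finite. Now (I) follows from Proposition \ref{reduce}(iii) and Theorem \ref{ram}.
\end{proof}

\begin{cor}\label{qaff}
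If $X$ is a rigid quasi-affine variety, in any characteristic, then $\Aut^\circ(X)$ is a torus.
\end{cor}

\begin{proof}
The semi-abelian variety $\Aut^\circ(X)$ acts faithfully and locally finitely on $H^0(X,\cO_X)$. It therefore acts faithfully on a finite-dimensional subspace, and is affine.
\end{proof}

\section{A characterization of semi-abelian varieties}

In this section we apply Theorem \ref{rigid} to varieties on which $\Aut(X)$ has an open orbit. We first relate $\Aut(X)$ to its normal subgroup $\Aut^\circ(X)$.

\begin{lem}\label{spread}
Let $X$ be a variety defined over an algebraically closed subfield $k_0\subseteq k$.
\begin{enumerate}
\item[\rm (i)] Each coset of $\Aut^\circ(X)$ contains an automorphism defined over $k_0$.
\item[\rm (ii)] If $k_0\neq k$, $\dim X>0$ and $\Aut(X)$ has an open orbit, then $\Aut^\circ(X)$ is non-trivial.
\end{enumerate}
\end{lem}

\begin{proof}
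(i) An automorphism $a$ and its inverse are defined over a finitely generated $k_0$-algebra $R_0\subseteq k$. This gives a family parametrized by the variety $\Spec(R_0\otimes_{k_0}k)$. One member is $a$, and the members at $k_0$-points are defined over $k_0$.

(ii) Otherwise $\Aut(X)$ preserves $X(k_0)$, by (i). But a non-empty open set meets both $X(k_0)$ and its complement in $X(k)$.
\end{proof}

\begin{thm}\label{sab}
For a variety $X$ over an uncountable field $k$, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (I)] $X$ is isomorphic to a semi-abelian variety.
\item[\rm (II)] $X$ is rigid and $\Aut(X)$ is transitive on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Only ${\rm (II)}\Rightarrow{\rm (I)}$ needs proof. By Theorem \ref{rigid}, $G=\Aut^\circ(X)$ is semi-abelian. By Lemma \ref{spread}(i), with $k_0$ countable, $G$ has countable index in $\Aut(X)$. So $X$ is a countable union of $G$-orbits, all of the same dimension. As $k$ is uncountable, that dimension is $\dim X$. Hence $X$ is a single orbit, and is isomorphic to a quotient group of $G$.
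\end{proof}

\begin{thm}\label{trans}
Suppose that $k$ has infinite transcendence degree over its prime field, and that $\Aut(X)$ is $2$-transitive on an open orbit $X_0\subseteq X$. Then $\SAut(X)$ is transitive on $X_0$, and $X$ is unirational. If in addition $k$ has characteristic zero and $X$ is quasi-affine of dimension at least two, then $\SAut(X)$ is infinitely transitive on $X_0$.
\end{thm}

\begin{proof}
We may assume that $\dim X>0$. Fix $x\in X_0$. The action on $X_0$ is faithful and $2$-transitive, so every non-trivial normal subgroup of $\Aut(X)$ is transitive on $X_0$. The variety $X$ is defined over the algebraic closure of a finitely generated field. By Lemma \ref{spread}(ii), $G=\Aut^\circ(X)$ is non-trivial, and hence transitive on $X_0$.

Suppose that $X$ is rigid. By Theorem \ref{rigid}, $G$ is semi-abelian. Being commutative, it acts simply transitively on $X_0$. Choose $g_1,g_2\in G$ of distinct prime orders. Some $a\in\Aut(X)$ fixes $x$ and sends $g_1x$ to $g_2x$. Then $ag_1a^{-1}=g_2$, which is impossible. Thus the normal subgroup $\SAut(X)$ is non-trivial, and so is transitive on $X_0$.

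Choose $\Ga$-subgroups $H_1,\dots,H_m$ for which the irreducible set $\overline{H_m\cdots H_1x}$ has maximal dimension. This set is stable under every $\Ga$-action, so it equals $X$. Hence there is a dominant morphism $\A^m\to X$.

Since $X$ has a non-trivial $\Ga$-action, the last assertion follows from the theorem of Arzhantsev recalled in Section 1 \cite[Theorem 2]{A}.
\end{proof}

\begin{rem}
Let $k$ be as in Theorem \ref{trans}. By Lemma \ref{spread}(ii) and Corollary \ref{qaff}, a quasi-affine variety of positive dimension with an open $\Aut(X)$-orbit has a non-trivial action of $\Ga$ or $\Gm$. Over such fields this answers \cite[Problem 1]{A} in the negative.
\end{rem}

The hypothesis on $k$ was used only to show that $\Aut^\circ(X)$ is non-trivial. A negative answer to the next question would therefore remove it.

\begin{qn}\label{qbar}
Let $k$ have finite transcendence degree, for instance $k=\overline{\mathbb Q}$. Can $\Aut(X)$ have an open orbit on a variety $X$ of positive dimension when $\Aut^\circ(X)$ is trivial?
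\end{qn}

\section{Some examples}

We close with three examples on the scope of the theorems. An affine variety of dimension at least two which is not rigid has an infinite-dimensional automorphism group, since a $\Ga$-action can be rescaled by any invariant function. For other varieties, Theorems \ref{rigid} and \ref{alg} describe different classes.

\begin{ex}
Let $X$ be the complement of a point in $\mathbb P^2$. An automorphism of $X$ preserves $\cO(1)$ and acts on its three-dimensional space of sections. So $\Aut(X)$ is the stabilizer of the point in $\mathrm{PGL}_3$. This is an algebraic group, although $X$ is neither rigid nor complete.
\end{ex}

The second example shows that characteristic zero is needed for condition (III) of Theorem \ref{indalg}.

\begin{ex}
Let $k$ have characteristic $p>0$, and let $\cG$ be the union of the groups $W_n$ of Witt vectors of length $n$, embedded in one another by the Verschiebung. Then $\cG$ is connected, has infinite dimension and does not contain $\Gm$. Its elements killed by $p$ form a group of dimension one, so it does not contain $\Ga^2$.
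\end{ex}

The last example shows that the algebraic subgroups of a connected affine ind-group need not generate a dense subgroup, although by Theorem \ref{indalg} they detect infinite dimension.

\begin{ex}
Let $k$ have characteristic zero, and put
$$
\cG=\left\{g\in\mathrm{SL}_2(k[s])~\Big|~g\equiv\begin{pmatrix}1+cs&0\\0&1-cs\end{pmatrix}\bmod s^2\text{ for some }c\in k\right\}.
$$
The curves $a\mapsto g(as)$ show that $\cG$ is connected. The map $\chi(g)=c$ is a homomorphism to $\Ga$. It is surjective: the matrices
$$
N_\pm=\frac12\begin{pmatrix}1&\pm1\\ \mp1&-1\end{pmatrix}
$$
are nilpotent, and $\chi\big((1+csN_+)(1+csN_-)\big)=c$.

Suppose that $g$ lies in an algebraic subgroup. Its powers have bounded degree in $s$, so its trace is constant, and hence equal to $2$. Then $(g-1)^2=0$, and the coefficient of $s^2$ gives $c=0$. Thus every algebraic subgroup lies in the proper closed subgroup $\ker\chi$.
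\end{ex}

\end{document}
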